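\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{property}[theorem]{}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ov}{\overline}
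\def\<{\langle}
\def\>{\rangle}
\renewcommand{\phi}{\varphi}

\title[Simple $p$-local compact groups]{Identity components and simple $p$-local compact groups at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime. We show that every saturated fusion system over a discrete $p$-toral group has an identity component, and we determine its structure. It follows that an infinite simple $p$-local compact group either comes from a $p$-compact group, or has a maximal torus of index $p$ in its Sylow subgroup and so belongs to the list of Oliver and Ruiz. The identity component is obtained from a product of subgroups in a local group of the linking system.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to classify the infinite simple $p$-local compact groups at odd primes, and to show that an arbitrary $p$-local compact group at such a prime has a canonical identity component. For example, we will see that an infinite simple fusion system whose Weyl group has order divisible by $p^2$ is never exotic.

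Saturated fusion systems over discrete $p$-toral groups were introduced by Broto, Levi and Oliver \cite{BLO07} as common models for compact Lie groups and $p$-compact groups. Each of them has a unique centric linking system \cite{LL}, so we do not distinguish between such a fusion system and a $p$-local compact group. The classification of these objects was put forward as a problem by Gonz\'alez \cite{Gon}. A first difficulty is that there is no evident analogue of the identity component of a Lie group. He proposed to look for an irreducible subsystem of full rank, in the following sense.

\begin{Def}
Let $\F$ be a saturated fusion system over a discrete $p$-toral group $S$, and let $T\cong(\Z/p^\infty)^r$ be the maximal torus of $S$.
\begin{itemize}
\item The \emph{Weyl group} of $\F$ is $\Aut_\F(T)$.
\item An element of $S$ is \emph{toral} if it is $\F$-conjugate to an element of $T$.
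\item A subsystem has \emph{full rank} if its underlying group contains $T$.
\item $\F$ is \emph{irreducible} if it has no proper normal subsystem of full rank, and \emph{simple} if it has exactly two normal subsystems.
\end{itemize}
\end{Def}

Gonz\'alez described the irreducible components in rank one. Our first theorem gives their existence and uniqueness in every rank.

\begin{Th}\label{A}
Let $p$ be odd and let $\F$ be a saturated fusion system over a discrete $p$-toral group $S$ with maximal torus $T$. Then $\F$ has a normal subsystem $\F_0$ over a subgroup $S_0$ such that the following hold:
\begin{itemize}
\item[(a)] $S_0$ is the set of toral elements of $S$, and $C_{S_0}(T)=T$.
\item[(b)] $\F_0$ is contained in every subnormal subsystem of full rank, and it is the only such subsystem which is irreducible.
\end{itemize}
\end{Th}

We call $\F_0$ the \emph{identity component} of $\F$. It need not come from a $p$-compact group. Gonz\'alez, Lozano and Ruiz \cite{GLR} found exotic simple examples at every odd prime, and Oliver and Ruiz \cite[Section~5]{OR} classified the infinite simple systems with $|S:T|=p$. We show that all exotic behavior of identity components comes from factors whose torus has index $p$. The remaining factors belong to the following irreducible reflection groups over $\Q_p$:
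\begin{equation}\label{list}\tag{$*$}
\begin{gathered}
\Sym(n)\ \ (n\geq 2p),\qquad G(m,m,n)\ \ (n\geq 2p,\ 2\leq m\mid p-1),\\
W(E_8)\ \ (p=3,5),\qquad W(F_4),\ W(E_6),\ W(E_7)\ \ (p=3).
\end{gathered}
\end{equation}

\begin{Th}\label{B}
In the situation of Theorem~\ref{A}, we have
\[\F_0\cong\bigl(\F_{T_0}(T_0)\times\E_1\times\cdots\times\E_k\bigr)/Z,\]
where $T_0$ is a discrete $p$-torus, $Z$ is a finite central subgroup, and each $\E_i$ is a saturated fusion system over a group $S_i$ such that one of the following holds:
\begin{itemize}
\item[(i)] The maximal torus of $S_i$ has index $p$.
\item[(ii)] $\E_i$ is the fusion system of a connected $p$-compact group whose Weyl group is listed in \eqref{list}.
\end{itemize}
\end{Th}

\begin{Th}\label{C}
Let $p$ be odd and let $\F$ be a simple fusion system over an infinite discrete $p$-toral group $S$ with maximal torus $T$. Then one of the following holds:
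\begin{itemize}
\item[(i)] $|S:T|=p$, and $\F$ is one of the systems classified in \cite[Section~5]{OR}.
\item[(ii)] $\F$ is the fusion system of a center-free connected $p$-compact group whose Weyl group is listed in \eqref{list}.
\end{itemize}
\end{Th}

The groups in (ii) are $PSU(n)$, the generalized Grassmannians of type $G(m,m,n)$, and the adjoint forms of the indicated exceptional groups. Sequential realizability is decided for both kinds of system in \cite[Sections~8 and 9]{BLO24}. By Theorem~\ref{C}, those results cover all infinite simple systems at odd primes.

\smallskip

Our use of local groups is in the spirit of the work of Chermak and Henke \cite{CH}. For finite $S$, they show that normal subsystems correspond to partial normal subgroups of a linking locality $\L$. Products, which are hard to form in $\F$, can then be formed in $\L$ and carried back. Their theorem does not apply to infinite $S$, so we work directly in the local groups $N_\L(P)$.

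We form products there twice. First we attach to certain subgroups of order $p$ of the Weyl group, called roots, a small piece of fusion as in $SU(p)$ or $PSU(p)$. These pieces and the normalizer of $T$ need not generate $\F$. The missing morphisms are obtained in Section~\ref{S:Products} by multiplying subgroups of a local group. Then, in Section~\ref{S:Normal}, we multiply subgroups attached to the roots to obtain a normal subgroup of $N_\L(C_S(T))$, from which $\F_0$ is read off.

\smallskip

We close with some remarks on background and sources. The analysis in Sections~\ref{S:Essential} and \ref{S:Roots} extends that of the case $|S:T|=p$ in \cite{OR}, and our root groups are relatives of the pearls of Grazian \cite{Gra}. Lemma~\ref{L:Split} adapts an argument of Tits \cite{Tits}. We use the classification of $p$-compact groups \cite{AGMV} to supply and to name the models in case (ii). The classification of finite simple groups enters our proofs only in Section~\ref{S:Linear}, and only for $p\geq 5$, through the method of Guralnick and Saxl \cite{GS}. The prime $2$ is not treated.

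\section{Definitions and preliminary results}

\textbf{From now on $p$ is odd, $\F$ is a saturated fusion system over a discrete $p$-toral group $S$ with maximal torus $T$, and $W:=\Aut_\F(T)$.}

\smallskip

We follow the terminology of \cite{BLO07,BLO14}, but write maps as exponents. Normal subsystems are defined as in \cite[Definition~I.6.1]{AKO}, by the invariance, Frattini and extension conditions. A \emph{subtorus} is a divisible subgroup of $S$. Every subtorus lies in $T$, and $P^\circ$ denotes the largest subtorus of $P$. The order of $P$ is the pair consisting of its rank and $|P:P^\circ|$, ordered lexicographically.

The subgroups of $S$ and the local groups below are locally finite, and we use coprime action without comment. We also use that $P<N_Q(P)$ whenever $P<Q\leq S$, together with the following facts.
\begin{itemize}
\item[(F1)] Every $P\leq S$ is sent to a fully normalized conjugate by a morphism defined on $N_S(P)$. If $P$ is fully normalized (fully centralized), then $N_\F(P)$ (respectively $C_\F(P)$) is saturated \cite[Lemma~1.7, Theorem~2.3]{BLO14}.
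\item[(F2)] $W$ is finite, and every morphism between subgroups of $T$ is the restriction of an element of $W$ \cite[Lemma~2.4]{BLO07}.
\item[(F3)] There are finitely many classes of centric radical subgroups. Every morphism is a composite of restrictions of automorphisms of fully normalized centric radical subgroups \cite[Corollary~3.5, Theorem~3.6]{BLO07}.
\item[(F4)] For centric $P$, write $N_\L(P)$ for the automorphism group of $P$ in the centric linking system \cite{LL}. It contains $N_S(P)$, it has $P$ as a self-centralizing normal subgroup, and $N_\L(P)/P\cong\Out_\F(P)$ is finite. The morphisms between overgroups of $P$ in $N_S(P)$ which normalize $P$ are exactly the conjugation maps by elements of $N_\L(P)$ (cf. \cite[Appendix]{BLO14}).
\end{itemize}

\begin{lemma}\label{L:Toral}
Let $P$ be $\F$-conjugate to a subgroup of $T$ and set $U:=C_T(P)^\circ$. Then $P$ has a fully centralized conjugate in $T$, and some morphism $PU\to T$ is the identity on $(P\cap T)U$. In particular, a toral element which centralizes $T$ lies in $T$.
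\end{lemma}

\begin{proof}
A morphism from a subgroup of $T$ onto a fully centralized subgroup extends to $T$, so its image lies in $T$. A morphism from $P$ onto such a conjugate extends to $PU$ and sends the subtorus $U$ into $T$. Now compose with an element of $W$, using (F2). If $U=T$, then injectivity forces $P\leq T$.
\end{proof}

We call $E$ \emph{essential} if it is centric and fully normalized and $\Out_\F(E)$ has a strongly $p$-embedded subgroup.

\begin{lemma}\label{L:Alperin}
Let $\F'$ be a proper subsystem of $\F$ over $S$ which contains $\Aut_\F(S)$. Then there is an essential subgroup $E$ such that the elements of $N_\L(E)$ inducing morphisms of $\F'$ form a subgroup $M_0\geq N_S(E)$ with $M_0/E$ strongly $p$-embedded in $N_\L(E)/E$. In particular, $\F$ is generated by the automorphisms of $S$ and of the essential subgroups.
\end{lemma}

\begin{proof}
By (F3), choose $E$ fully normalized and centric radical, of maximal order subject to $\Aut_\F(E)\not\subseteq\F'$. Every morphism whose domain has larger order lies in $\F'$. So by (F4), the proper subgroup $M_0$ contains the normalizer of $P$ whenever $E<P\leq N_S(E)$.
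\end{proof}

We will often meet a torus of rank $p-1$ on which a group $\sigma=\<s\>$ of order $p$ acts faithfully. It is isomorphic to $\Q_p(\zeta)/\Z_p[\zeta]$, where $s$ acts as a primitive $p$th root of unity $\zeta$. Hence $s-1$ is surjective, and the module is \emph{uniserial}: its invariant subgroups form a chain with factors of order $p$. Its module automorphisms of finite order form the group $\sigma\times\mu_{p-1}$. Note also that a faithful $\Q_p$-representation of a group of order $p^2$ has degree at least $2(p-1)$.

\section{Essential subgroups which do not contain the torus}\label{S:Essential}

\textbf{Throughout this section $E$ is an essential subgroup with $T\not\leq E$, $M:=N_\L(E)$, and $M_0\geq N_S(E)$ is a subgroup such that $M_0/E$ is strongly $p$-embedded in $M/E$.}

\smallskip

Set $A:=T\cap E$ and $B:=N_T(E)$. Then $A<B$ and $[E,B]\leq A$.

\begin{property}\label{3.1}
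We have $N_M(A)\leq M_0$. If $g\in M\setminus M_0$, then every $p$-element of $M$ normalizing $A$ and $A^g$ lies in $E$.
\end{property}

\begin{proof}
The elements of $N_M(A)$ which centralize $A$ and $E/A$ form a normal $p$-subgroup $O$ of $N_M(A)$ containing $B$. As $OE/E$ meets $M_0/E$ nontrivially, its normalizer lies in $M_0/E$. The second claim follows since $(M_0\cap M_0^g)/E$ is a $p'$-group.
\end{proof}

Every $M$-conjugate of $A$ contains $E^\circ$ with the same finite index. Choose $g\in M\setminus M_0$ with $|AA^g:A|$ minimal, and set
\[Q:=AA^g,\quad Z:=A\cap A^g,\quad \ov Q:=Q/Z,\quad X:=A/Z,\quad Y:=A^g/Z,\quad V:=T/Z.\]
Then $Z\leq Z(Q)$, the group $\ov Q=X\times Y$ is finite abelian, and $Y$ acts on $V$. Moreover, $\<B,B^g\>$ centralizes $Z$ and $E/Q$.

If $b\in B^g\setminus E$, then $b\notin M_0$ and $AA^b\leq Q$. So $AA^b=Q$ and $A\cap A^b=Z$. Replacing $g$ by $b$, we assume from now on that $g$ centralizes $Z$ and $E/Q$.

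Let $G$ be the group induced on $\ov Q$ by the $\F$-automorphisms of $Q$ normalizing $Z$, and let $\ov E$ be the image of $E$ in $G$. Then $\ov E$ commutes with the images of $B$ and $g$. In particular, $X\cong Y$ as $\ov E$-modules.

\begin{property}\label{3.2}
For $b\in B\setminus A$, the map $\lambda_b\colon Y\to X$, $y\mapsto[y,b]$, is an isomorphism. The group $\ov Q$ is elementary abelian, and $C_V(Y)=X$.
\end{property}

\begin{proof}
As $b\notin M_0^g$, minimality gives $Q=A^gA^{gb}$. So $\lambda_b$ is surjective, hence bijective. Since $\lambda_{b^p}=p\lambda_b$ is not surjective, $b^p\in A$ and $p\lambda_b=0$. If $C_V(Y)/X$ were nontrivial, it would contain a nontrivial fixed point of $E$. This would give $b\in B\setminus A$ with $\lambda_b=0$.
\end{proof}

Thus $N_T(Q)/A$ acts faithfully on $\ov Q$, and its group of $E$-fixed points is $B/A$.

\begin{property}\label{3.3}
$\Aut_E(Q)$ is a Sylow $p$-subgroup of the stabilizer of $A$ and $A^g$ in $\Aut_\F(Q)$. In particular, $\ov E$ is a Sylow $p$-subgroup of $N_G(X)\cap N_G(Y)$. The centralizer in $S$ of any $\F$-conjugate of $Q$ has rank at most that of $Z$.
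\end{property}

\begin{proof}
Let $K\geq\Aut_E(Q)$ be a Sylow $p$-subgroup of this stabilizer. Choose $\phi$ such that $Q^\phi$ is fully normalized and $K^\phi\leq\Aut_S(Q^\phi)$, and extend $\phi$ to $E$. Let $P$ be the preimage of $K^\phi$ in $N_S(Q^\phi)$. By \ref{3.1}, $N_P(E^\phi)$ induces inner automorphisms on the centric subgroup $E^\phi$. Hence $P=E^\phi$. So $K=\Aut_E(Q)$ and $C_S(Q^\phi)\leq E^\phi$. The last claim follows because $Q^\phi$ is fully centralized and $E^\circ\leq Z$.
\end{proof}

\begin{property}\label{3.4}
There is a decomposition $\ov Q=\ov Q_1\times\cdots\times\ov Q_m$, where $\ov Q_i=X_i\times Y_i$ with $X_i\leq X$ and $Y_i\leq Y$ of order $p$, such that the following hold:
\begin{itemize}
\item[(a)] $G$ contains the product of the groups $G_i:=SL(\ov Q_i)$, and these are induced by automorphisms centralizing $Z$. The group $\ov E$ permutes the $\ov Q_i$ transitively.
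\item[(b)] $V=V_1\times\cdots\times V_m$, where $V_i$ is a $Y$-invariant torus of rank $p-1$, centralized by $Y_j$ for $j\neq i$, and $C_{V_i}(Y_i)=X_i$.
\end{itemize}
\end{property}

\begin{proof}
As $C_V(Y)$ is finite, $V$ is generated by the tori $C_V(Y_0)^\circ$, where $Y_0$ runs over the hyperplanes of $Y$. Let $v\neq1$ be a $Y$-fixed point of such a torus, and let $y\in Y\setminus Y_0$. Then $v\in X$, and $v=[y,x]$ for some $x$ in this torus. A preimage of $x$ in $T$ normalizes $Q$. It induces a transvection on $\ov Q$ with center $\<v\>$ and axis $XY_0$. Let $\T$ be the set of subgroups of order $p$ generated by these transvections.

The group generated by an $\ov E$-orbit on $\T$ contains a nontrivial fixed point of $\ov E$, which is induced by some $b\in B\setminus A$. So by \ref{3.2}, the centers of the members of the orbit span $X$, and their axes intersect in $X$. Likewise, the centers of the members of $\T^g$ span $Y$, and their axes intersect in $Y$.

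Let $t\in\T$ and $t'\in\T^g$. Suppose that the center of one of them lies in the axis of the other, but not conversely. Then $[t,t']$ is a group of transvections which normalizes $X$ and $Y$ and centralizes exactly one of them. This is impossible by \ref{3.3}, since $X\cong Y$ as $\ov E$-modules. Hence either each center lies in the other axis, or neither does. Join $t$ and $t'$ in the second case.

Let $\Delta_1,\dots,\Delta_m$ be the components of the resulting graph. Let $\ov Q_i$ be spanned by the centers in $\Delta_i$, and set $G_i:=\<\Delta_i\>$. Then $G_i$ centralizes $\ov Q_j$ for $j\neq i$. Since all axes together intersect trivially, $\ov Q$ is the direct product of the $\ov Q_i$. For the same reason, a nontrivial $G_i$-submodule of $\ov Q_i$ contains a center from $\Delta_i$, and then all of them by connectedness. So $G_i$ is irreducible on $\ov Q_i$. By the previous paragraph, $\ov E$ is transitive on the components. Moreover, $\lambda_b$ maps $Y_i:=Y\cap\ov Q_i$ isomorphically onto $X_i:=X\cap\ov Q_i$.

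By a theorem of McLaughlin \cite{McL}, an irreducible linear group over $\mathbb F_p$ generated by transvections, with $p$ odd, is the special linear or the symplectic group. Suppose $\dim Y_i\geq2$. If $G_i=SL(\ov Q_i)$, we again find a transvection which normalizes $Y$ and centralizes $X$, a contradiction. So $G_i$ is the symplectic group of a form $\beta$. The subspaces $X_i$ and $Y_i$ are totally isotropic, and their common stabilizer in $G_i$ is $GL(Y_i)$. By \ref{3.3}, $\ov E$ contains a Sylow $p$-subgroup of this stabilizer, and hence an element acting on $Y_i$ as a transvection. This element commutes with $b$. So it preserves the nondegenerate symmetric form $\beta([y,b],y')$ on $Y_i$, which is impossible in odd characteristic.

Thus $\dim Y_i=1$ and (a) holds. Now $|\T|=m$, so exactly $m$ of the tori $C_V(Y_0)^\circ$ are nontrivial, and their fixed point groups are the $X_i$. Call them $V_i$. As $|X_i|=p$, each has rank $p-1$. The map $\prod V_i\to V$ is injective on $Y$-fixed points, so it is an isomorphism.
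\end{proof}

\begin{property}\label{3.5}
$N_G(X)$ permutes the subgroups $X_1,\dots,X_m$.
\end{property}

\begin{proof}
Let $K$ be the finite group induced on $V$ by $N_W(A)\cap N_W(Z)$. By (F2) it suffices to prove the claim for $K$. The group $N_K(Y)$ permutes the $V_i$, hence the $X_i$. A $p$-element of $N_K(Y)$ centralizing $X$ normalizes each $V_i$ and acts on it as an element of $Y_i$, so it lies in $Y$. Thus $Y$ is a Sylow $p$-subgroup of $C_K(X)$, and $K=C_K(X)N_K(Y)$.
\end{proof}

Write $Q_i$ for the preimage of $\ov Q_i$ in $Q$.

\begin{prop}\label{P:Essential}
There is an element $h\in M\setminus M_0$ of order $4$ which centralizes $Z$ and $E/Q$ and normalizes each $Q_i$, such that the following hold for $C:=C_E(h)$ and $R_i:=[Q_i,h]$.
\begin{itemize}
\item[(a)] $E=R_1\cdots R_mC$, $C\cap T=Z$, and $[Q_i,Q_j]=1$ for $i\neq j$. The group $C$ permutes the $R_i$, and $N_C(R_i)$ centralizes $R_i$.
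\item[(b)] $Q_i=R_iZ$, and $R_i$ is elementary abelian of order $p^2$ or extraspecial of order $p^3$ and exponent $p$. The group $\<B,h\>$ normalizes $R_i$ and induces $SL_2(p)$ on $R_i/R_i'$.
\item[(c)] $R_i=\<e_i,n_i\>$ with $n_i\in A^g$ and $e_i\in[T,n_i]$. The torus $[T,n_i]$ has rank $p-1$, maps onto $V_i$, and meets $Z$ in $R_i'$.
\item[(d)] Every $\F$-automorphism of $Q$ centralizing $Z$ and $\ov Q$ is inner.
\item[(e)] If $m=1$, then $[C,B]\leq Z$.
\end{itemize}
\end{prop}

\begin{proof}
Set $H:=\<B,B^g\>$. By \ref{3.4}(b), $N_T(Q)$ induces $\<\T\>$ on $\ov Q$. So the image of $H$ lies in $\prod G_i$, and it projects onto each factor by \ref{3.2}. It commutes with $\ov E$, which is transitive on the factors, so each projection is an isomorphism. The kernel of the action of $H$ on $\ov Q$ is a $p$-group, and it lies in $E$ by \ref{3.1}. Hence $HE/E\cong SL_2(p)$.

Choose a $2$-element $h\in H$ with $X^h=Y$. Then $h$ has order $4$ and $HE=\<B,h\>E$, so $h\notin M_0$. The involution $\tau:=h^2$ inverts $\ov Q$. Thus $C=C_E(\tau)$ and $R_i=[Q_i,\tau]$.

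\textbf{(a)} The commutator map $\ov Q_i\times\ov Q_j\to Z$ is $G_i$-invariant, so it is trivial for $i\neq j$. The $p$-group $N_C(R_i)$ commutes with $h$, so it centralizes $\ov Q_i$. Each coset of $Z$ in $Q_i$ contains exactly one element inverted by $\tau$, and these elements generate $R_i$. So $N_C(R_i)$ centralizes $R_i$. The rest follows from coprime action.

\textbf{(b,c)} An element $x\in Q$ inverted by $\tau$ has $x^p\in Z$, so $x^p=1$. Two such elements generate $R_i$, which gives its structure. Choose one of them, $n_i$, in $A^g$.

Let $b\in B\setminus A$. As $\tau E$ is central in $HE/E$, we have $\tau^b=\tau^r$ for some $r\in R_1\cdots R_m$. Since $R_i\unlhd Q$, it follows that $b$ normalizes $R_i$. So $e_i:=[n_i,b]$ lies in $R_i$, and it generates $X_i$ modulo $Z$. As $n_i$ centralizes $Z$, the rank and the image of $[T,n_i]$ are given by \ref{3.4}(b). By uniseriality, $[T,n_i]\cap Z$ is generated as a module by $[e_i,n_i]$, so it equals $R_i'$.

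\textbf{(d)} These automorphisms form a normal $p$-subgroup of the stabilizer in \ref{3.3}, so they lie in $\Aut_E(Q)$. They are inverted by $\tau$, and $[E,\tau]\leq Q$.

\textbf{(e)} If $m=1$, then $C^b=C^r=C$, so $[C,b]\leq C\cap T=Z$.
\end{proof}

\section{Roots}\label{S:Roots}

\begin{definition}
A \emph{root} of $\F$ is a subgroup $\sigma\leq\Aut_S(T)$ of order $p$, generated by the automorphism induced by a toral element, such that $T_\sigma:=[T,\sigma]$ has rank $p-1$. We set $U_\sigma:=C_T(\sigma)^\circ$.
\end{definition}

Thus $T=T_\sigma U_\sigma$. The group $C_W(U_\sigma)$ acts faithfully on $T/U_\sigma$. So it has $\sigma$ as a Sylow $p$-subgroup, and its commutator with $T$ is $T_\sigma$. Hence $N_W(U_\sigma)$ normalizes $T_\sigma$, and $N_S(U_\sigma)=C_S(\sigma)$.

If $R$ is a group as in Proposition~\ref{P:Essential}(b), write $\Aut^1(R)$ for the group of automorphisms with determinant $1$ on $R/R'$. It centralizes $R'$, and $\Aut^1(R)/\Inn(R)\cong SL_2(p)$.

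\begin{prop}\label{P:Root}
Let $\sigma$ be a root and $U:=U_\sigma$. Then $C_S(\sigma)=DC$, where $[D,C]=1$, $U\leq C$, and $D=T_\sigma\<n\>$ for an element $n$ of order $p$ inducing a generator of $\sigma$. There is a subgroup $R=\<e,n\>$ with $e\in T_\sigma$, of one of the types in Proposition~\ref{P:Essential}(b), such that $D\cap C=R'$ and the following hold:
\begin{itemize}
\item[(a)] $\alpha\times\id_C\in\Aut_\F(RC)$ for every $\alpha\in\Aut^1(R)$.
\item[(b)] Every element of $D$ is sent into $T_\sigma$ by a morphism which is the identity on $C$. Every toral element of $C_S(U)$ lies in $DT$.
\item[(c)] There is $\delta\in\Aut_\F(DC)$ of order $p-1$ which centralizes $C$, restricts to an element of $\Aut^1(R)$, and acts faithfully on $\<n\>$.
\item[(d)] $RU$ is not $\F$-conjugate to a subgroup of $T$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $\psi\in\Hom_\F(N_S(U),S)$ with $U^\psi$ fully normalized. The image of $\psi$ contains the full preimage of $\sigma^\psi$ in $S$, so a decomposition for $\sigma^\psi$ can be pulled back. We may therefore assume that $U$ is fully normalized. By Lemma~\ref{L:Toral} we may then replace $\F$ by $N_\F(U)$.

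Now $T$ is not strongly closed, so there is an essential subgroup $E$ with $T\not\leq E$. Choose $E$ of maximal order and use the notation of Section~\ref{S:Essential}. The group $N_U(E)$ centralizes the $M$-invariant subgroup $U\cap E$ and the quotient $E/(U\cap E)$. So it lies in $O_p(M)=E$. Hence $U\leq E$, and then $U\leq Z$ and $m=1$. Put $R:=R_1$, $n:=n_1$, $e:=e_1$ and $D:=T_\sigma\<n\>$. Note that $n$ induces a generator of $\sigma$.

The group $C$ acts on $V$ as a subgroup of $Y$. It centralizes $B/Z$ by Proposition~\ref{P:Essential}(e), whereas $Y$ does not. So $C$ centralizes $V$, hence $T_\sigma$, hence $D$. We have $TE=DC$ and $D\cap C=T_\sigma\cap Z=R'$.

The group generated by $R$, $B\cap T_\sigma$ and $h$ centralizes $C$ and induces $\Aut^1(R)$ on $R$. This gives (a). Every element of $D\setminus T_\sigma$ is $T_\sigma$-conjugate to a power of $n$, so the first claim in (b) follows. Now let $dc$ be a toral element centralizing $U$, with $d\in D$ and $c\in C$. Then $c$ centralizes $T=T_\sigma U$, and $dc$ is conjugate to $tc$ for some $t\in T_\sigma$. By Lemma~\ref{L:Toral}, $c\in T$. So (b) holds once we know that $S=DC$.

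Let $x\in N_S(DC)$. We have just seen that $n^x\in nT$. After multiplying $x$ by an element of $T_\sigma$, we have $n^x\in nU$. As $T/U$ is uniserial, $x$ normalizes $A$ and $Z$. So $x$ normalizes $Q$ and centralizes $\ov Q$. The elements of $DC$ with these two properties form the group $RC=E$. Hence $x\in N_S(E)$, and $x\in E$ by \ref{3.1}. Thus $DC$ is self-normalizing, and $S=DC$.

\textbf{(c)} Choose $\alpha\in\Aut^1(R)$ of order $p-1$ normalizing $\<n\>$ and $\<e\>$. Then $\alpha\times\id_C$ normalizes $\Aut_S(E)$, so it extends to $N_S(E)=BE$. By Lemma~\ref{L:Alperin} and the maximality of $E$, this extension is a composite of restrictions of automorphisms of overgroups of $T$. So it extends further to $TE=S$. Take for $\delta$ the $p'$-part of such an extension. It has order $p-1$ because $E$ is centric.

\textbf{(d)} Suppose otherwise. Then $R$ is abelian and $R\cap U=1$. By Lemma~\ref{L:Toral} there is a morphism $\phi$ on $C_S(R)=E$ with $R^\phi\leq T$. So $E^\phi$ centralizes a subgroup of order $p^2$ of $T/U$. As $S$ acts on $T/U$ through $\sigma$, the group $E^\phi$ centralizes $T/U$, and therefore $T_\sigma$. This is impossible, since $E^\phi$ is centric and has maximal torus $U$.
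\end{proof}

We call the $T_\sigma$-conjugates of $R$ the \emph{root groups} of $\sigma$. If they are abelian, then $T=T_\sigma\times U_\sigma$ and $R\cap T=C_{T_\sigma}(\sigma)$. Otherwise $R'=C_{T_\sigma}(\sigma)$ and $T\cap C=C_T(\sigma)$. In both cases $C_S(R)=Z(R)C$.

\begin{lemma}\label{L:Canonical}
Keep the notation of Proposition~\ref{P:Root}.
\begin{itemize}
\item[(a)] $D$ is the set of $x\in C_S(U)$ which are sent into $T_\sigma$ by a morphism on $\<x\>U$ normalizing $U$.
\item[(b)] Let $x$ be a toral element inducing a generator of $\sigma$. Then $R$ is nonabelian if and only if $\<x\>C_T(\sigma)$ is $\F$-conjugate to a subgroup of $T$.
\item[(c)] If $U$ is fully normalized, then $R$ is fully centralized.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{(a)} By Proposition~\ref{P:Root}(b), the elements of $D$ have this property. Conversely, such an $x$ has the form $du$ with $d\in D$ and $u\in U$. It is sent to $tu$, with $t\in T_\sigma$, by a morphism fixing $U$ pointwise. By (F2), $tu$ is $N_W(U)$-conjugate into $T_\sigma$. So $u\in T_\sigma$.

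\textbf{(b)} The group $\<x\>C_T(\sigma)$ is $T$-conjugate to $\<n\>C_T(\sigma)$. Apply Proposition~\ref{P:Root}(a) if $R$ is nonabelian, and (d) otherwise.

\textbf{(c)} Choose $\phi$ on $RC$ with $R^\phi$ fully centralized. The elements of $R^\phi$ are toral. So by Lemma~\ref{L:Toral} and Proposition~\ref{P:Root}(d), $R^\phi$ acts nontrivially on $T$. Hence $C_T(R^\phi)^\circ=U^\phi$, and $R^\phi C_S(R^\phi)\leq N_S(U^\phi)$. By (F1) we may assume $U^\phi=U$. Then $R^\phi\leq D$ by (a), so $C_S(R^\phi)=C_D(R^\phi)C$. Every element of $D\setminus T_\sigma$ has a centralizer of order $p^2$ in $D$. It follows that $|C_S(R^\phi)|\leq|C_S(R)|$.
\end{proof}

\begin{lemma}\label{L:Extend}
Let $R$ be $\F$-conjugate to a root group, let $h\in\Aut^1(R)$ have order $4$, and let $R\leq P\leq RC_S(R)$. Then $h$ has a unique extension $\hat h\in\Aut_\F(P)$ of order $4$ with $[P,\hat h]=R$.
\end{lemma}

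\begin{proof}
By Lemma~\ref{L:Canonical}(c) and the extension axiom, we may assume that $R$ is a fully centralized root group. Then $h\times\id_C$ restricts to such an extension. If $R$ is nonabelian, any such extension centralizes $R'$ and $C_P(R)/R'$. So it centralizes $C_P(R)$ and is unique.

If $R$ is abelian, two extensions differ by an automorphism centralizing $R$ and $P/R$. To see that this automorphism is trivial, we may assume that $P$ is fully normalized in $C_\F(R)$, which is a saturated system over $R\times C$. Such automorphisms form a normal $p$-subgroup of $\Aut_{C_\F(R)}(P)$, so they are induced by $C$. They are trivial because $P=R\times(P\cap C)$.
\end{proof}

By Lemma~\ref{L:Canonical}, the group $D$ and the root groups depend only on $\sigma$. So does $C$, which is the group of fixed points of $\hat h$ on $RC_S(R)$. We write $D_\sigma:=D$ and $C_\sigma:=C$.

\section{Products of root automorphisms}\label{S:Products}

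\begin{definition}\label{D:Diagonal}
Let $\Omega$ be a set of roots such that $D_\tau\leq C_\sigma$ for distinct $\sigma,\tau\in\Omega$. For each $\sigma\in\Omega$, choose a root group $R_\sigma$ and an element $h_\sigma\in\Aut^1(R_\sigma)$ of order $4$. Let $C\leq S$ permute the pairs $(R_\sigma,h_\sigma)$ by conjugation, and suppose $N_C(R_\sigma)\leq C_\sigma$ for all $\sigma$. Set $R:=\prod R_\sigma$. The automorphism of $RC$ which is $h_\sigma$ on $R_\sigma$ and the identity on $C$ is called \emph{diagonal}.
\end{definition}

This automorphism is well defined, since $R\cap C\leq\prod R_\sigma'$. When $C$ permutes the roots nontrivially, the individual $h_\sigma$ do not extend to $RC$. We therefore form their product in a local group.

\begin{prop}\label{P:Diagonal}
Every diagonal automorphism is a morphism in $\F$.
\end{prop}

\begin{proof}
Apply a morphism on $N_S(R)$ which makes $R$ fully normalized, and keep the same notation for the images. Each $R_\sigma$ is now $\F$-conjugate to a root group. By uniqueness, the extensions of $h_\sigma$ in Lemma~\ref{L:Extend} still centralize $N_C(R_\sigma)$ and $R_\tau$ for $\tau\neq\sigma$. We use only these properties.

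The group $P:=RC_S(R)$ is centric. Let $k_\sigma\in N_\L(P)$ be an element of order $4$ inducing $\hat h_\sigma\in\Aut_\F(P)$, and set $K_\sigma:=R_\sigma\<k_\sigma\>$. Any two choices of $k_\sigma$ are conjugate under $Z(P)$, and $[Z(P),k_\sigma]\leq R_\sigma$. So $K_\sigma$ depends only on $(R_\sigma,h_\sigma)$.

Consequently $C$ permutes the groups $K_\sigma$, and these groups normalize each other. For $\sigma\neq\tau$ we get
\[[K_\sigma,K_\tau]\leq K_\sigma\cap K_\tau\leq Z(R_\sigma)\cap Z(R_\tau).\]
The last group is a $p$-group centralized by $K_\sigma$ and $K_\tau$. Hence $[K_\sigma,K_\tau]=1$.

The group $N_C(R_\sigma)$ centralizes $R_\sigma$, and therefore $K_\sigma/R_\sigma$. By (F4), $k_\sigma$ induces an $\F$-automorphism of $R_\sigma N_C(R_\sigma)$ with commutator $R_\sigma$. So $k_\sigma$ centralizes $N_C(R_\sigma)$ by Lemma~\ref{L:Extend}. We may thus choose the elements $k_\sigma$ so that $C$ permutes them. Their product centralizes $C$, normalizes $PC$, and induces the required automorphism of $RC$.
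\end{proof}

\begin{prop}\label{P:EssentialDiagonal}
The element $h$ of Proposition~\ref{P:Essential} induces a diagonal automorphism of $E$.
\end{prop}

\begin{proof}
Use the notation of Section~\ref{S:Essential}. The toral element $n_i$ induces a generator of a root $\sigma_i$. In this proof we write $T_i,U_i,D_i,C_i$ for the groups attached to $\sigma_i$. The images of $T_i$ and $U_i$ in $V$ are $V_i$ and $\prod_{j\neq i}V_j$, so $T_i\cap U_i\leq Z$. For $j\neq i$, the group $Q_j$ centralizes $T_i$ and $n_i$.

Fix $i$. By Proposition~\ref{P:Root}(b), $n_i=nu$ with $n\in D_i$ and $u\in U_i$. For $j\neq i$, the element $n_j$ normalizes $D_i$ and $U_i$, so $[u,n_j]\in D_i\cap U_i\leq Z$. Thus $\ov u:=uZ$ lies in $C_V(Y)=X$, and indeed in $\prod_{j\neq i}X_j$. In particular $n\in Q$. Set $R_i^*:=\<e_i,n\>$.

\smallskip

\emph{Step~1: $R_i^*$ is a root group of $\sigma_i$.} It suffices to show that the root groups are abelian exactly when $R_i$ is.

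Suppose $R_i$ is nonabelian. The group $\<n_i\>Z\leq A^g$ is conjugate into $T$, so $\<n_i\>ZU_i$ is too, by Lemma~\ref{L:Toral}. The latter contains $\<n\>C_{T_i}(\sigma_i)U_i$. By Proposition~\ref{P:Root}(d), the root groups are nonabelian.

Suppose $R_i$ is abelian but the root groups are not. Then $T_i\cap U_i=1$, and $\<e_i,u\>Z\leq C_T(\sigma_i)\leq C_i$. An element of $Q_j$, for $j\neq i$, has the form $tc$ with $t\in T_i$ and $c\in C_i$. It commutes with $nu$, while $[t,n]\in T_i$ and $[c,u]\in U_i$. So $[t,n]=1$ and $t\in C_i$. Hence $Q\leq\<n\>C_i$. By Proposition~\ref{P:Root}(b), a morphism fixing $Z$ pointwise sends $Q$ into $T_iC_i$. The image is centralized by $T_iZ$, contrary to \ref{3.3}.

\smallskip

\emph{Step~2: $Q_i=R_i^*Z$.} We have $Z\leq C_i$. In the nonabelian case this holds because $Z\leq C_T(\sigma_i)$. In the abelian case $Z\cap T_i=1$, and the decomposition of $V$ gives $Z\leq U_i$. Further, $[Q,n]\leq Z\cap D_i=R_i'$, which implies $Q\leq R_i^*C_i$. So each $\alpha\in\Aut^1(R_i^*)$ extends to some $\hat\alpha\in\Aut_\F(Q)$ centralizing $Q\cap C_i$. In particular, $\hat\alpha$ centralizes $Z$ and each $X_j$ with $j\neq i$.

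Choose $\alpha$ with $n^\alpha=e_i$, and choose $s\in G_i$ sending $n_iZ$ to $e_iZ$. Then $s^{-1}\hat\alpha$ centralizes $X_j$ for $j\neq i$ and sends $e_iZ$ to $e_iuZ$. By \ref{3.5}, $\ov u=1$.

\smallskip

\emph{Step~3: Conclusion.} The elements of $G$ which centralize $\ov Q_i$ and $\ov Q/\ov Q_i$ form a submodule of $\bigoplus_{j\neq i}\Hom(\ov Q_j,\ov Q_i)$ for $G_1\times\cdots\times G_m$. The summands are irreducible and pairwise nonisomorphic, and each contains an element contradicting \ref{3.5}. So this submodule is trivial.

Choose $\alpha_i\in\Aut^1(R_i^*)$ of order $4$ acting on $\ov Q_i$ as $h$ does. By the previous paragraph, $\hat\alpha_i$ induces an element of $G_i$. So it centralizes $Q_j$ for $j\neq i$. Hence $Q_j\leq C_i$, and $D_j=T_jR_j^*\leq C_i$.

By Proposition~\ref{P:Essential}(d), $h|_Q$ and $\prod\hat\alpha_i$ differ by an inner automorphism, so they are conjugate under $\Inn(Q)$. Therefore $R_i=[Q_i,h]=R_i^*$. Finally, Lemma~\ref{L:Extend}, applied to the action of $h$ on $R_iN_C(R_i)$, gives $N_C(R_i)\leq C_i$.
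\end{proof}

\begin{theorem}\label{T:Generation}
$\F$ is generated by the diagonal automorphisms and the $\F$-automorphisms of the overgroups of $T$.
\end{theorem}

\begin{proof}
These morphisms generate a subsystem $\F'$ by Proposition~\ref{P:Diagonal}. If $\F'\neq\F$, take $E$ and $M_0$ as in Lemma~\ref{L:Alperin}. Then $T\not\leq E$. The element $h\notin M_0$ of Proposition~\ref{P:Essential} induces a morphism of $\F'$ by Proposition~\ref{P:EssentialDiagonal}, a contradiction.
\end{proof}

\section{Linear groups generated by Frobenius groups}\label{S:Linear}

By Proposition~\ref{P:Root}(c), each root lies in a Frobenius group $AGL_1(p)$ with the same fixed torus. We now classify the relevant linear groups. The notation in this section is independent of the previous ones.

\begin{theorem}\label{T:Linear}
Let $G\leq GL_d(\Q_p)$ be finite and absolutely irreducible, with $p^2$ dividing $|G|$. Suppose that $G$ is generated by a conjugation-invariant family of subgroups $H_\sigma\cong AGL_1(p)$, where $\sigma=O_p(H_\sigma)$, each with commutator space of dimension $p-1$. Then $G$ is one of the reflection groups in \eqref{list}.
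\end{theorem}

\begin{proof}
If $p=3$, each $H_\sigma\cong\Sym(3)$ is generated by reflections. An irreducible reflection group over $\Q_3$ is a Weyl group or has order $48$ \cite{CE}. Among these, the groups generated by reflection subgroups of type $A_2$ and of order divisible by $9$ are those in \eqref{list}.

Let $p\geq5$. Extend scalars to $\mathbb C$, and call the resulting module $V$ and its character $\chi$. Set $V_\sigma:=[V,\sigma]=[V,H_\sigma]$, an irreducible $H_\sigma$-module. We have $d\geq2(p-1)$. A generator $s$ of $\sigma$ has each primitive $p$th root of unity as a simple eigenvalue, so
\begin{equation}\label{E:chi}
\chi(s)=d-p\geq 3d/8.
\end{equation}

\emph{Step~1: The imprimitive case.} Suppose that $G$ permutes transitively a system of at least two blocks. If some $\sigma$ moves a block, then the blocks are lines, and $\sigma$ permutes $p$ of them and centralizes the others.

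Suppose that $\sigma$ fixes all blocks but $H_\sigma$ moves one. As $H_\sigma$ centralizes $C_V(\sigma)$, this block lies in $V_\sigma$. So $V_\sigma$ is a sum of blocks. For $g\in G$, the space $V_\sigma\cap V_{\sigma^g}$ is then $\sigma$-invariant and defined over $\Q_p$, so it is $0$ or $V_\sigma$. Hence the distinct spaces $V_{\sigma^g}$ form a system of at least two blocks of dimension $p-1$. By the same reasoning, a block of this new system moved by some $H_\tau$ would equal $V_\tau$, which $H_\tau$ fixes. So no generator moves a block, a contradiction.

It follows that the blocks are lines. As $H_\sigma$ is nonabelian, every $\sigma$ acts on them as a $p$-cycle. The group $H_\sigma$ is $2$-transitive on the $p$ lines concerned and centralizes the others. So the permutation group induced by $G$ is primitive. It contains $\Alt(d)$ by Jordan's theorem, since $d\geq p+3$.

A diagonal element of order $p$ would be nonscalar. Its commutator with a suitable lift of a $3$-cycle would have order $p$ and at most three nontrivial eigenvalues, which is impossible over $\Q_p$. So the diagonal subgroup is a $p'$-group, and $d\geq2p$.

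Given $\sigma$, choose a conjugate $\tau$ such that the two $p$-cycles share exactly one line. Rescale the basis so that each of $H_\sigma$ and $H_\tau$ fixes the sum of the $p$ basis vectors concerned. Then both consist of permutation matrices. They contain odd permutations, so they generate $\Sym(2p-1)$ by Jordan's theorem. Thus $G$ is generated by reflections which interchange two lines. So $G=G(m,m,d)$ with $m\geq 2$, and $m\mid p-1$ by \cite{CE}.

\smallskip

\emph{Step~2: Reduction to almost simple groups.} Now let $G$ be primitive. We first note that $s$ is not of the form $s_1\otimes s_2$ with both factors of degree at least $2$. Indeed, if $s_1$ has a repeated eigenvalue, then $s_2$ is scalar and $s$ has no simple eigenvalue. The same holds for $s_2$. If neither has a repeated eigenvalue, then $d-p+1\leq\sqrt d$, contrary to $d-p+1\geq d/2\geq4$.

Let $K$ be a minimal noncentral normal subgroup of $G$. By Clifford theory and the previous remark, $K$ is irreducible. It is either an $r$-group with $K/Z(K)$ a symplectic space of order $d^2$, or a central product of quasisimple groups.

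In the first case $r\neq p$, because $Z(G)\leq\mu_{p-1}$. Then $|[K/Z(K),s]|=x^2$ for an integer $x>1$ with $x^2\equiv1\pmod p$, and $|\chi(s)|=d/x\leq d/4$. This contradicts \eqref{E:chi}. If $K$ has several quasisimple factors, then $s$ normalizes none of them. So $|\chi(s)|\leq d^{1/p}$, again contrary to \eqref{E:chi}.

Hence $K$ is quasisimple. With $L:=K/Z(K)$ we have $G/Z(G)\leq\Aut(L)$, so $p^2$ divides $|\Aut(L)|$. For $x\in G$ let $\alpha(x)$ be the least number of $L$-conjugates of the image of $x$ which generate a subgroup containing $L$. Let $t$ be an involution of $H_\sigma$. Since $\dim[V,t]=(p-1)/2$, irreducibility gives
\begin{equation}\label{E:alpha}
d\leq\alpha(t)(p-1)/2\qquad\text{and}\qquad d\leq\alpha(s)(p-1).
\end{equation}

\emph{Step~3: Sporadic and alternating groups.} If $L$ is sporadic, then $p\leq13$, and $\alpha(s)\leq3$ by \cite[Theorem~3.1]{DPZ}. By the character degrees in \cite{Atlas}, the conditions $p^2\mid|L|$ and $2(p-1)\leq d\leq3(p-1)$ leave only $K=6.Suz$ with $p=5$ and $d=12$. Its center does not embed in $\mu_4$.

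Let $L=\Alt(n)$, so that $n\geq2p$. As $t$ inverts $s$, it is not a transposition. Hence $\alpha(t)\leq n/2$ by \cite[Lemma~6.1]{GS}, and $d\leq n(n-2)/8$. This is less than the smallest spin degree $2^{\lfloor(n-2)/2\rfloor}$. It is also less than half of $n(n-3)/2$, the first degree of $\Sym(n)$ beyond $n-1$ \cite{Ras}. So $K=\Alt(n)$, and $V$ is the natural module of dimension $n-1$.

\smallskip

\emph{Step~4: Groups of Lie type.} The following bounds hold whenever $p^2$ divides $|\Aut(L)|$ for a prime $p\geq5$. The bounds on $\alpha$ are from \cite[Sections~3--5]{GS}, and those on $d$ are from \cite{LS,TZ,Lub}. The small exceptions to these results do not satisfy the divisibility condition.

The bounds on $p$ come from the order formulas. For instance, for $L_n^\varepsilon(q)$ with $p>q$, let $e$ be the order of $\varepsilon q$ modulo $p$. Then either $2e\leq n$, or $p^2$ divides $q^e-\varepsilon^e$.
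\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|c|c|c}
L&\alpha(t)\leq&p-1\leq&d\geq\\\hline
L_2(q)&4&\sqrt{q+1}-1&(q-1)/2\\
L_3^\pm(q)&4&q&q^2-q\\
L_n^\pm(q),\ n\geq4&\max(n,6)&q^{n/2}&(q^n-q)/(q+1)\\
B_\ell(q),\ C_\ell(q),\ D_\ell^\pm(q)&2\ell+1&q^{\ell/2}&(q^\ell-1)/2\\
{}^2B_2(q),\ {}^2G_2(q)&5&\sqrt{2q}&(q-1)\sqrt{q/2}\\
G_2(q)&5&q&3q\\
{}^3D_4(q),\ {}^2F_4(q)',\ F_4(q)&8&q^2+q&q^5-q^3+q\\
E_6^\pm(q),\ E_7(q),\ E_8(q)&11&(q+1)^4&q^9(q^2-1)
\end{array}
\]
As $p-1\geq4$, only the third and fourth rows are compatible with \eqref{E:alpha}.

In the third row, $(n,q)$ is one of $(4,2)$, $(4,3)$, $(5,2)$, $(6,2)$. The divisibility condition leaves $L_6(2)$ with $p=7$. Then $d\leq18$, contrary to the table.

In the fourth row, we have $\ell=2$ and $q\leq5$, or $\ell\leq4$ and $q\leq3$, or $5\leq\ell\leq8$ and $q=2$. In the last case $d\leq136$, whereas these groups have minimal degree at least $154$. In the other cases the divisibility condition gives $p=5$, and either $L\in\{Sp_4(4),PSp_4(5)\}$ or $\ell=4$. For the first two groups $d\leq10$, while their minimal degrees are $18$ and $12$. If $\ell=4$, then $d\leq18$. By \cite{TZ,Atlas}, this forces $L=\Omega_8^+(2)$, $d=8$ and $K=W(E_8)'$.

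\smallskip

\emph{Step~5: Conclusion.} In the two remaining cases, $K$ is the derived subgroup of a real reflection group $G^*$, equal to $\Sym(n)$ or $W(E_8)$. The normalizer of $K$ in $GL(V)$ is $G^*\mathbb C^\times$, and each $\sigma$ lies in $K$.

Let $\lambda w\in H_\sigma$, with $\lambda$ a scalar and $w\in G^*$. This element centralizes the nonzero space $C_V(\sigma)$, which is defined over $\mathbb R$. So $\lambda=\pm1$. For $\Sym(n)$, the space $C_V(\sigma)$ is the permutation module on the points fixed by $\sigma$, so $\lambda=1$. For $E_8$ we have $-1\in G^*$. Thus $K\leq G\leq G^*$. Since $H_\sigma$ contains an element of determinant $-1$, we get $G=G^*$.
\end{proof}

\section{A normal subgroup of the torus normalizer}\label{S:Normal}

\textbf{For the rest of the paper set $S_T:=C_S(T)$ and $N:=N_\L(S_T)$.}

\smallskip

The subgroup $S_T$ is centric, and every morphism defined on it normalizes it. So $S$ is a Sylow $p$-subgroup of $N$, and $N$ induces $W$ on $T$. Moreover, conjugation by an element of $N$ between any two subgroups of $S$ is a morphism in $\F$.

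\subsection{The subgroups attached to the roots}

Let $\Sigma$ be the set of $W$-conjugates of roots. By the extension axiom, the members of $\Sigma$ contained in $\Aut_S(T)$ are roots. By Lemma~\ref{L:Canonical}(b), conjugate roots have isomorphic root groups.

For a root $\sigma$, let $\delta$ be as in Proposition~\ref{P:Root}(c), and set
\[H_\sigma:=\<\sigma,\delta|_T\>\cong AGL_1(p).\]
This group consists of the elements of $N_W(\sigma)$ which centralize $U_\sigma$ and act on $C_{T_\sigma}(\sigma)$ in a prescribed way. The action is trivial if the root groups are nonabelian, and dual to the action on $\sigma$ otherwise. Indeed, an element which centralizes $\sigma$, $U_\sigma$ and $C_{T_\sigma}(\sigma)$ lies in $\sigma$. This description defines $H_\sigma$ for all $\sigma\in\Sigma$, compatibly with conjugation.

\begin{definition}
For $\sigma\in\Sigma$, let $N_\sigma$ be generated by the $p'$-elements of $N$ which centralize $S_T/T$ and induce elements of $H_\sigma$ on $T$. Set $N_0:=\<T,N_\sigma\colon\sigma\in\Sigma\>$.
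\end{definition}

The group $N$ permutes the subgroups $N_\sigma$, so $N_0\unlhd N$.

\begin{lemma}\label{L:Nsigma}
Let $\sigma$ be a root, and let $k\in N$ be an element of order $p-1$ inducing $\delta$ on $C_S(\sigma)$. Then $N_\sigma=D_\sigma\<k\>$. In particular, $N_\sigma/T_\sigma\cong H_\sigma$, $D_\sigma=O_p(N_\sigma)$ and $C_\sigma=C_S(N_\sigma)$.
\end{lemma}

\begin{proof}
The group $K:=D_\sigma\<k\>$ is generated by its $p'$-elements and centralizes $C_\sigma$. As $S_T=T_\sigma(S_T\cap C_\sigma)$, it centralizes $S_T/T$. The elements of $N$ centralizing $T$ and $S_T/T$ form a normal $p$-subgroup, so they lie in $S_T$. Hence the generators of $N_\sigma$ lie in the central product $K(S_T\cap C_\sigma)$, and therefore in $K$. Finally, $C_S(D_\sigma)=C_{T_\sigma}(\sigma)C_\sigma$. Either $C_{T_\sigma}(\sigma)\leq C_\sigma$, or $k$ acts nontrivially on $C_{T_\sigma}(\sigma)$.
\end{proof}

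Let $V$ be the complexification of the $p$-adic representation of $W$ given by $T$, with an invariant Hermitian form. Join $\sigma,\tau\in\Sigma$ if $[V,\sigma]$ and $[V,\tau]$ are not orthogonal. Let $\Sigma_1,\dots,\Sigma_k$ be the components of this graph. For $1\leq i\leq k$, let $T_i$, $W_i$ and $N_i$ be generated respectively by the groups $T_\sigma$, $H_\sigma$ and $N_\sigma$ with $\sigma\in\Sigma_i$. Set
\[W_0:=W_1\times\cdots\times W_k,\qquad T_0:=C_T(W_0)^\circ.\]
Then $T=T_0T_1\cdots T_k$.

A $W_i$-invariant subspace either contains the irreducible $H_\sigma$-module $[V,\sigma]$, where $\sigma\in\Sigma_i$, or is orthogonal to it. So $W_i$ is irreducible on $[V,W_i]$. By Theorem~\ref{T:Linear}, either $W_i$ has Sylow $p$-subgroups of order $p$, or $W_i$ is listed in \eqref{list}.

\begin{lemma}\label{L:Product}
We have $N_i/T_i\cong W_i$, and $[N_i,N_j]=1$ for $1\leq i<j\leq k$. Hence $N_0$ is a central product of $T_0,N_1,\dots,N_k$, and $N_0/T\cong W_0$.
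\end{lemma}

\begin{proof}
The group $N_i\cap C_N(T)$ centralizes $T$ and $S_T/T$, so it is a $p$-group. It centralizes each $N_\sigma/T_\sigma$, so it is central modulo $T_i$. As $N_i$ is generated by $p'$-elements, $(N_i\cap C_N(T))/T_i$ is a quotient of the $p$-part of the Schur multiplier of $W_i$.

This $p$-part is trivial. That is clear if the Sylow $p$-subgroups are cyclic. The multiplier of a Weyl group is a $2$-group \cite{IY}, and $G(m,m,n)$ is an extension of $\Sym(n)$ by a normal $p'$-subgroup.

If $\sigma\in\Sigma_i$ and $\tau\in\Sigma_j$, then $N_\sigma$ and $N_\tau$ normalize each other. Their commutator lies in $T_\sigma\cap T_\tau$, which both centralize. Being generated by $p'$-elements, they commute.
\end{proof}

\subsection{Factors with a reflection group}

\begin{lemma}\label{L:Split}
Suppose that $W_i$ is listed in \eqref{list}. Then the following hold:
\begin{itemize}
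\item[(a)] $\Sigma_i$ consists of all subgroups $\sigma\leq W_i$ of order $p$ such that $[T_i,\sigma]$ has rank $p-1$. For each of them, $T_\sigma\cap C_{T_i}(\sigma)^\circ\neq1$. In particular, the root groups are nonabelian.
\item[(b)] $H^1(W_i;T_i)=H^2(W_i;T_i)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{(a)} These subgroups are generated by Coxeter elements of parabolic subgroups of type $A_{p-1}$. They form one conjugacy class, except in $W(F_4)$, where they form two (see \cite{Car} for the exceptional types). In $W(F_4)$, the parabolic subgroups of either class generate a proper subgroup. This gives the first claim.

Each such $\sigma$ lies in a reflection subgroup $\Sym(p+1)$, whose reflection representation has $p$-defect zero. So $T_i$ contains a torus $(\Z/p^\infty)^p$ whose factors are permuted by $\sigma$. In this torus, $T_\sigma$ meets the diagonal nontrivially.

\textbf{(b)} The group $G(m,m,n)$ has a normal $p'$-subgroup without nontrivial fixed points on $T_i$, so its cohomology vanishes.

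In the other cases $W_i$ is a Coxeter group. For a simple reflection $s$, let $T_s$ be the torus of rank one inverted by $s$. We claim that $T_s\cap T_t=1$ for distinct simple reflections $s,t$. This group is centralized by $st$ and lies in $T_sT_t=[T_i,st]$. So the claim holds unless $st$ has order $p=3$. In that case $\<s,t\>=H_\sigma$ for $\sigma=\<st\>$. By (a), this group centralizes $C_{T_\sigma}(\sigma)$, and the claim follows.

In an extension of $W_i$ by $T_i$, the involutions lifting $s$ form a coset $n_sT_s$. Let $u=n_sn_t\cdots$ and $u'=n_tn_s\cdots$ be the two sides of the braid relation. Write $u=n_sw$ and $u'=wn_r$ with $r\in\{s,t\}$. Then $wn_rw^{-1}$ is an involution lifting $s$, so $u'u^{-1}\in T_s$. By symmetry $u'u^{-1}\in T_t$, so $u=u'$. Hence the extension splits.

The homomorphism $T_i\to\prod_sT_s$ given by the commutators with the $n_s$ has finite kernel, so it is surjective. Therefore any two families $(n_s)$ are conjugate under $T_i$, and $H^1(W_i;T_i)=0$.
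\end{proof}

\begin{lemma}\label{L:Centralizer}
Set $C_*:=C_{S_T}(N_0)$. Then $S_T=TC_*$.
\end{lemma}

\begin{proof}
An element $c\in S_T$ normalizes $N_i$ and centralizes $T_i$ and $N_i/T_i$. So it defines a class in $H^1(W_i;T_i)$. This class vanishes by Lemma~\ref{L:Split} if $W_i$ is listed in \eqref{list}. Otherwise a root $\sigma$ is a Sylow $p$-subgroup of $W_i$, and the restriction of the class to $\sigma$ vanishes because $c\in T_\sigma C_\sigma$. Thus $c$ acts on each $N_i$ as an element of $T_i$. Now apply Lemma~\ref{L:Product}.
\end{proof}

\section{The identity component}

Set $S_i:=S\cap N_i$ for $0\leq i\leq k$. This is a Sylow $p$-subgroup of the subnormal subgroup $N_i$, and $S_0=T_0S_1\cdots S_k$. For $i\geq1$, let $\E_i$ be the fusion system over $S_i$ generated by $\F_{S_i}(N_i)$ and the diagonal automorphisms with $\Omega\subseteq\Sigma_i$ and $C\leq S_i$.

\subsection{The factors}

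\begin{prop}\label{P:Factors}
The system $\E_i$ is saturated, and every element of $S_i$ is $\E_i$-conjugate into $T_i$. Either $|S_i:T_i|=p$, or $W_i$ is listed in \eqref{list} and $\E_i$ is the fusion system of a connected $p$-compact group with Weyl group $W_i$.
\end{prop}

\begin{proof}
Suppose first that $W_i$ is listed in \eqref{list}. By \cite[Theorem~1.1]{AGMV}, there is a connected $p$-compact group $\X$ with discrete maximal torus $T_i$ and Weyl group $W_i$. Its fusion system $\F_\X$ is saturated \cite[Theorem~10.7]{BLO07}. As $\X$ is connected, $T_i$ is self-centralizing and every element is toral \cite{DW}. So $\F_\X$ has the same set $\Sigma_i$, the same type of root groups, and the same groups $H_\sigma$, by Lemma~\ref{L:Split}(a).

By Lemma~\ref{L:Split}(b), the local group of $T_i$ for $\F_\X$ is isomorphic to $N_i$ as an extension of $W_i$ by $T_i$. We may arrange that the Sylow subgroups correspond. In both groups, $N_\sigma$ is generated by the $p'$-elements in the preimage of $H_\sigma$. So by Lemma~\ref{L:Nsigma}, the isomorphism matches the groups $D_\sigma$, the root groups, and the centralizers $C_\sigma\cap S_i$. Hence it matches the diagonal automorphisms. Theorem~\ref{T:Generation} and (F4), applied to $\F_\X$, give $\F_\X\cong\E_i$.

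\smallskip

Suppose now that $|S_i:T_i|=p$. Then $S_i=T_iD_\sigma$ for a unique root $\sigma$. Let $R=\<e,n\>$ be a root group and set $E:=R(T_i\cap C_\sigma)$. The system $\E_i$ is generated by $\F_{S_i}(N_i)$ and the action of $\Aut^1(R)$ on $E$. Every element of $S_i\setminus T_i$ is $T_\sigma$-conjugate into $E$, and from there $\E_i$-conjugate into $T_i$.

We determine the centric subgroups. Let $P\not\leq T_i$ contain $Z(S_i)$. Up to $S_i$-conjugacy, $n\in P$. As $T_i/Z(S_i)$ is uniserial, the overgroups of $\<n\>Z(S_i)$ form a chain. If $R$ is abelian, its first member is $E$. Otherwise the first member is conjugate to a proper subgroup of $T_i$, and the second is $E$. So the $\E_i$-centric subgroups are $T_i$ and the $S_i$-conjugates of the overgroups of $E$. Their morphisms generate $\E_i$.

By \cite[Theorem~4.2]{BLO14}, it now suffices to check the saturation axioms on the centric subgroups. On those not conjugate to $E$, the system $\E_i$ agrees with the saturated system $\F_{S_i}(N_i)$. This also gives the continuity axiom. The conjugates of $E$ form one $S_i$-class, and
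\[\Aut_{\E_i}(E)=\Aut^1(R)\Aut_{N_i}(E),\]
with the first factor normal. The group $\Aut_{S_i}(E)$ is a Sylow $p$-subgroup of both factors, so $E$ is fully automized. It is normal in $\Aut_{N_i}(E)$, and its normalizer in $\Aut^1(R)$ is generated by itself and $\delta|_E$. By Lemma~\ref{L:Nsigma}, its normalizer in $\Aut_{\E_i}(E)$ is therefore $\Aut_{N_i}(E)$. Since $|N_{S_i}(E):E|=p$, the subgroup $E$ is receptive.
\end{proof}

The kernel $Z$ of the multiplication map $T_0\times S_1\times\cdots\times S_k\to S_0$ is finite. Its projection to $S_i$ centralizes $N_i$. By Lemma~\ref{L:Nsigma}, this projection lies in $C_\sigma$ for every root $\sigma\in\Sigma_i$, so it is central in $\E_i$. Define
\[\F_0:=\bigl(\F_{T_0}(T_0)\times\E_1\times\cdots\times\E_k\bigr)/Z,\]
regarded as a fusion system over $S_0$. Direct products and central quotients preserve saturation, so $\F_0$ is saturated.

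\begin{lemma}\label{L:F0}
\begin{itemize}
\item[(a)] $\F_0$ is generated by $\F_{S_0}(N_0)$ and the diagonal automorphisms with $C\leq S_0$. In particular, $\F_0\subseteq\F$.
\item[(b)] If $x\in S_0$, $s\in S_T$ and $xs$ is toral, then $s\in T$.
\item[(c)] Let $T\leq P\leq S_0$ and $\phi\in\Hom_\F(P,S)$. If $g\in N$ induces $\phi|_T$, then $\phi$ is conjugation by $gt$ for some $t\in T$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{(a)} For a root $\sigma\in\Sigma_i$, the groups $T_0$ and $S_j$ with $j\neq 0,i$ lie in $C_\sigma$, by Lemmas~\ref{L:Nsigma} and \ref{L:Product}. So a diagonal automorphism of $\E_i$, extended by the identity on the other factors, is again diagonal.

Conversely, let a diagonal automorphism with $C\leq S_0$ be given. Replace $\Omega$ by $\Omega\cap\Sigma_i$, and replace $C$ by the projection to $S_i$ of its preimage in the direct product. This gives a diagonal automorphism in $\E_i$. The product of these automorphisms restricts to the given one.

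\textbf{(b)} By Lemma~\ref{L:Centralizer} we may assume $s\in C_*$. The group $C_*$ lies in every $C_\sigma$. So by Proposition~\ref{P:Diagonal}, each generator in (a) extends to a morphism of $\F$ which is the identity on $C_*$. By Proposition~\ref{P:Factors}, $xs$ is therefore conjugate to $ts$ for some $t\in T$. Lemma~\ref{L:Toral} gives $s\in T$.

\textbf{(c)} The group $P^g\leq N_0$ induces a subgroup of $\Aut_S(T)\cap W_0$ on $T$. As $N_0/T\cong W_0$, we get $P^g\leq S_0$. For $x\in P$, the toral element $x^\phi$ lies in $x^gS_T$, hence in $x^gT$ by (b). So $P^\phi=P^g$, and $\phi$ differs from conjugation by $g$ by an automorphism centralizing $T$ and $P^g/T$.

It remains to see that such automorphisms are induced by $T$. We have just shown that all $\F$-conjugates of $P$ are $N$-conjugates, so we may check this on a fully normalized one. There these automorphisms form a normal $p$-subgroup of its $\F$-automorphism group. So they are induced by $S_T$, and hence by $T$, using Lemma~\ref{L:Centralizer}.
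\end{proof}

\subsection{The proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{A} and \ref{B}]
By Proposition~\ref{P:Factors}, $\F_0$ has the structure stated in Theorem~\ref{B}. We show first that $\F_0\unlhd\F$.

By Lemma~\ref{L:F0}(c), $\Aut_\F(S_0)$ is induced by $N_N(S_0)$. This group normalizes $N_0$ and permutes the groups $N_\sigma$. So it permutes the generators of $\F_0$, and the invariance condition holds.

Consider now the generators of $\F$ in Theorem~\ref{T:Generation}. A diagonal automorphism of $RC$ restricts to a diagonal automorphism of $RC\cap S_0=R(C\cap S_0)$, which lies in $\F_0$. An automorphism of an overgroup $P$ of $T$ acts on $P\cap S_0$ as an element of $N$, by Lemma~\ref{L:F0}(c). The Frattini argument gives $N=N_0N_N(S_0)$. So this restriction is a morphism of $\F_0$ followed by an element of $\Aut_\F(S_0)$. Hence $S_0$ is strongly closed. Together with invariance, this also gives the Frattini condition.

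Every $\F_0$-automorphism of $S_0$ is induced by some $g\in N_0$. This element normalizes $C_S(S_0)=C_{S_T}(S_0)$, and
\[[C_S(S_0),g]\leq N_0\cap C_S(S_0)=Z(S_0).\]
So the extension condition holds, and $\F_0\unlhd\F$.

\smallskip

\textbf{(a)} Every element of $S_0$ is toral by Proposition~\ref{P:Factors}. The converse holds because $S_0$ is strongly closed. By Lemma~\ref{L:Product}, $C_{S_0}(T)=T$.

\textbf{(b)} Let $\D$ be a normal subsystem over a group $P\geq T$. We show that $\D_0=\F_0$. As $P$ is strongly closed, $S_0\leq P$.

Let $\sigma$ be a root with root group $R$, and set $E:=R(C_\sigma\cap P)$. The group $\Aut^1(R)$ lies in the normal closure of $\Aut_T(E)$ in $\Aut_\F(E)$, and so in $\Aut_\D(E)$. Hence $\D$ and $\F$ have the same roots. By Lemmas~\ref{L:Canonical} and \ref{L:Extend}, they also have the same groups $D_\sigma$, the same root groups, and the same groups $C_\sigma\cap P$ and $H_\sigma$.

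Every member of $\Sigma$ lies in the normal subgroup $\Aut_\D(T)$ of $W$, and is conjugate there to a root. So $\D$ has the same group $W_0$, and by (a) the same group $S_0$. Therefore $\D_0$ and $\F_0$ have the same diagonal automorphisms. Their remaining generators agree by Lemma~\ref{L:F0}(c), since these are determined up to $T$-conjugacy by their restrictions to $T$. Thus $\D_0=\F_0$.

By induction, $\D_0=\F_0$ for every subnormal subsystem $\D$ of full rank. In particular $\F_0\unlhd\D$. So $\F_0$ is irreducible, and $\D=\F_0$ whenever $\D$ is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Since $T\neq1$ and $\F$ is simple, we have $\F=\F_0$. The inner fusion system of a nontrivial torus is not simple, so $k\geq1$. The factor $\E_1$ is normal in the central product $\F_0$, so $\F=\E_1$. Now apply Proposition~\ref{P:Factors}. If $|S:T|=p$, then $\F$ is covered by \cite[Section~5]{OR}. Otherwise $\F$ is the fusion system of a connected $p$-compact group with Weyl group in \eqref{list}. This group is center-free, since a nontrivial center would give a proper nontrivial normal subsystem.
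\end{proof}

\begin{thebibliography}{AGMV}

\bibitem[AGMV]{AGMV} K.~K.~S. Andersen, J.~Grodal, J.~M. M{\o}ller and A.~Viruel, \emph{The classification of $p$-compact groups for $p$ odd}, Ann. of Math. \textbf{167} (2008).

\bibitem[AKO]{AKO} M.~Aschbacher, R.~Kessar and B.~Oliver, \emph{Fusion systems in algebra and topology}, Cambridge University Press, 2011.

\bibitem[Atlas]{Atlas} J.~H. Conway, R.~T. Curtis, S.~P. Norton, R.~A. Parker and R.~A. Wilson, \emph{Atlas of finite groups}, Oxford University Press, 1985.

\bibitem[BLO07]{BLO07} C.~Broto, R.~Levi and B.~Oliver, \emph{Discrete models for the $p$-local homotopy theory of compact Lie groups and $p$-compact groups}, Geom. Topol. \textbf{11} (2007).

\bibitem[BLO14]{BLO14} C.~Broto, R.~Levi and B.~Oliver, \emph{An algebraic model for finite loop spaces}, Algebr. Geom. Topol. \textbf{14} (2014).

\bibitem[BLO24]{BLO24} C.~Broto, R.~Levi and B.~Oliver, \emph{Realizability of fusion systems by discrete groups}, arXiv:2409.09703.

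\bibitem[Car]{Car} R.~W. Carter, \emph{Conjugacy classes in the Weyl group}, Compositio Math. \textbf{25} (1972).

\bibitem[CH]{CH} A.~Chermak and E.~Henke, \emph{Fusion systems and localities -- a dictionary}, Adv. Math. \textbf{410} (2022).

\bibitem[CE]{CE} A.~Clark and J.~Ewing, \emph{The realization of polynomial algebras as cohomology rings}, Pacific J. Math. \textbf{50} (1974).

\bibitem[DPZ]{DPZ} L.~Di~Martino, M.~A. Pellegrini and A.~E. Zalesski, \emph{On generators and representations of the sporadic simple groups}, Comm. Algebra \textbf{42} (2014).

\bibitem[DW]{DW} W.~G. Dwyer and C.~W. Wilkerson, \emph{Homotopy fixed-point methods for Lie groups and finite loop spaces}, Ann. of Math. \textbf{139} (1994).

\bibitem[Gon]{Gon} A.~Gonz\'alez, \emph{Irreducible $p$-local compact groups I. The structure of $p$-local compact groups of rank $1$}, arXiv:1312.5030.

\bibitem[GLR]{GLR} A.~Gonz\'alez, T.~Lozano and A.~Ruiz, \emph{Some new examples of simple $p$-local compact groups}, arXiv:1512.00284.

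\bibitem[Gra]{Gra} V.~Grazian, \emph{Fusion systems containing pearls}, J. Algebra \textbf{510} (2018).

\bibitem[GS]{GS} R.~M. Guralnick and J.~Saxl, \emph{Generation of finite almost simple groups by conjugates}, J. Algebra \textbf{268} (2003).

\bibitem[IY]{IY} S.~Ihara and T.~Yokonuma, \emph{On the second cohomology groups (Schur-multipliers) of finite reflection groups}, J. Fac. Sci. Univ. Tokyo Sect. I \textbf{11} (1965).

\bibitem[LS]{LS} V.~Landazuri and G.~M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra \textbf{32} (1974).

\bibitem[LL]{LL} R.~Levi and A.~Libman, \emph{Existence and uniqueness of classifying spaces for fusion systems over discrete $p$-toral groups}, J. London Math. Soc. \textbf{91} (2015).

\bibitem[L\"ub]{Lub} F.~L\"ubeck, \emph{Smallest degrees of representations of exceptional groups of Lie type}, Comm. Algebra \textbf{29} (2001).

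\bibitem[McL]{McL} J.~McLaughlin, \emph{Some groups generated by transvections}, Arch. Math. \textbf{18} (1967).

\bibitem[OR]{OR} B.~Oliver and A.~Ruiz, \emph{Reduced fusion systems over $p$-groups with abelian subgroup of index $p$: III}, arXiv:1708.08710.

\bibitem[Ras]{Ras} R.~Rasala, \emph{On the minimal degrees of characters of $S_n$}, J. Algebra \textbf{45} (1977).

\bibitem[TZ]{TZ} P.~H. Tiep and A.~E. Zalesskii, \emph{Minimal characters of the finite classical groups}, Comm. Algebra \textbf{24} (1996).

\bibitem[Tits]{Tits} J.~Tits, \emph{Normalisateurs de tores I. Groupes de Coxeter \'etendus}, J. Algebra \textbf{4} (1966).

\end{thebibliography}

\end{document}
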